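\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\n}{\mathsf n}
\newcommand{\nb}{\bar{\mathsf n}}
\newcommand{\sa}{\mathsf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\bff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\tfrac12}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Hecke $L$-functions at the special points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The purpose of this article is to prove that a Hecke--Maass cusp form $u$ for the modular group, with Laplace eigenvalue $\frac14+\kappa^2$, satisfies
\begin{align}
L(\hf+i\kappa,u)&\ll\kappa^{3/13+\eps},\label{i1}\\
L(\hf+i\kappa,u\otimes u_0)&\ll\kappa^{6/13+\eps},\label{i2}
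\end{align}
where $u_0$ is any fixed Hecke cusp form of level one. We also show that these exponents persist, relative to the analytic conductor, as the point moves along the critical line.

The size of an $L$-function on the critical line is measured against its analytic conductor, whose fourth root is the convexity bound. Most improvements come from placing the form in a small family and estimating a moment. At certain points the conductor is abnormally small, while the available families do not shrink in proportion. The conductor is then said to drop, and the known savings are much smaller than elsewhere. The points $\hf\pm i\kappa$, called the special points, are the basic instance.

We now fix the notation. Let $G=\mathrm{PSL}_2(\mathbb R)$ and $\Gamma=\mathrm{PSL}_2(\mathbb Z)$. Let $\kappa>0$, and let $\lambda(n)$ be the Hecke eigenvalues of $u$. They are real, and
\begin{equation}\label{hecke}
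\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2).
\end{equation}
The form $u_0$ may be holomorphic or real analytic, and its normalised eigenvalues are $\lambda_0(n)$. For $\Re s>1$ put
\[
L(s,u)=\sum_{n\ge1}\frac{\lambda(n)}{n^s},\qquad
L(s,u\otimes u_0)=\zeta(2s)\sum_{n\ge1}\frac{\lambda(n)\lambda_0(n)}{n^s}.
\]
At $s=\hf+it$ their conductors are of order $Q$ and $Q^2$, respectively, where
\begin{equation}
Q=Q(t)=(1+|t-\kappa|)(1+|t+\kappa|).
\end{equation}
Thus the convexity bounds are $Q^{1/4+\eps}$ and $Q^{1/2+\eps}$, and $Q\asymp\kappa$ at the special points.

Jutila and Motohashi \cite{JM} proved that, uniformly in $u$ and $t$,
\begin{equation}\label{JM}
L(\hf+it,u)\ll(\kappa+|t|)^{1/3+\eps}.
\end{equation}
This is $Q^{1/6+\eps}$ away from the special points, but it is no better than convexity when $t$ is within $\kappa^{1/3}$ of $\pm\kappa$. Interest in the special values comes from the deformation theory of Phillips and Sarnak \cite{PS}, and they are well understood on average. Young \cite{Yo} obtained an essentially sharp bound for the sixth moment of $L(\hf+i\kappa,u)$, and Chandee and Li \cite{CL} for the eighth. For a single form, however, even the latter gives only the convexity bound.

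The first subconvex bounds at the special points are contained in the general theorem of Michel and Venkatesh \cite{MV}, with unspecified exponents. Wu \cite{Wu} gave an explicit version, and Blomer and Khan \cite{BK2} treated an analogous problem in the level aspect. The strongest results known to us are those of Yang \cite{Ya}:
\begin{equation}\label{Yang}
L(\hf+it,u)\ll Q^{1/4-1/120+\eps},\qquad
L(\hf+it,u\otimes u_0)\ll Q^{1/2-1/60+\eps}.
\end{equation}
The second refines the saving $1/64$ of Humphries and Yang \cite{HY}. We shall more than double both savings.

\begin{theorem}
Uniformly in $u$ and in real $t$, we have
\begin{equation}
L(\hf+it,u)\ll Q^{1/4-1/52+\eps}.
\end{equation}
In particular, \eqref{i1} holds.
\end{theorem}

\begin{theorem}
For fixed $u_0$, uniformly in $u$ and in $|t|\ge\kappa/2$, we have
\begin{equation}
L(\hf+it,u\otimes u_0)\ll Q^{1/2-1/26+\eps}.
\end{equation}
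In particular, \eqref{i2} holds.
\end{theorem}

Both theorems are unconditional, and they follow from one estimate. To state it, put
\[
\n(x)=\mat1x01,\qquad \sa(y)=\mat{y^{1/2}}00{y^{-1/2}},\qquad \nb(s)=\mat10s1.
\]
Let $\be,\bh,\bff$ be the right derivatives along $\n(x)$, $\sa(e^r)$, $\nb(s)$. Let $\mathcal C$ be the space of smooth functions on $\Gamma\backslash G$ which have mean zero and are bounded together with each of their right derivatives of every order. It is stable under $\be,\bh,\bff$.

\begin{theorem}
Let $\phi\in\mathcal C$, and suppose that
\begin{equation}\label{phi}
\phi(\n(x)\sa(y))=\sum_{n\ge1}\phi_n(y)e(nx),\qquad
\phi_n(y)=0\ \text{ unless }\ 1\le ny\le16,
\end{equation}
where $e(x)=e^{2\pi ix}$. Then, for $t\ge\kappa/2$ and $0<N\le Q^{21/20}$,
\begin{equation}\label{main}
\sum_{n\ge1}\frac{\lambda(n)}{n^{1/2+it}}\,\overline{\phi_n(1/N)}
\ll N^{-1/2}(Q+N)^{6/13+\eps}.
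\end{equation}
\end{theorem}

The frame of the proof is that of Michel and Venkatesh. We write the sum as a triple product with an Eisenstein series, apply the amplifier of Duke, Friedlander and Iwaniec \cite{DFI}, and regroup the four factors produced by Cauchy's inequality. This is done in Section 4. All our Eisenstein series are bounded wave packets, so no regularisation is needed. We are left with oscillatory integrals on the quotients $\Gamma_0(q)\backslash G$, and, as Yang observed, the critical levels are $q=p_1^2p_2^2$.

The improvement on \eqref{Yang} has two sources. In Section 5 we prove a bound of Weyl strength for these integrals. It holds for an arbitrary function of level $q$, and therefore treats the whole dual spectrum at once. The function to which it is applied contains a long sum of Hecke operators. In Section 6 we estimate its norm on average over $p_1,p_2$, by exchanging the Hecke index with the level, using positivity, and exchanging them back. Theorems 1 and 2 are deduced in Section 7.

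\medskip
\noindent{\bf Convention.} The letter $\eps$ stands for an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $\eps$, on $u_0$, and on bounds for finitely many derivatives of the given members of $\mathcal C$ and of fixed weight functions. We put $\theta=1/9$.

\section{Basic identities}

We use the Haar measure $dg=y^{-2}dx\,dy\,ds$ for $g=\n(x)\sa(y)\nb(s)$. A matrix of positive determinant acts on $G$ through its image in $G$. The space $X_q=\Gamma_0(q)\backslash G$ has volume $V\psi(q)$, where $V$ is a constant and $\psi(q)=q\prod_{p\mid q}(1+1/p)$. Norms and inner products on $X_q$ refer to the probability measure, so they do not change when $q$ is replaced by a multiple. We write $S_j(\Phi)$ for the sum of the norms of the right derivatives of $\Phi$ of order at most $j$.

\begin{lemma}
For $W\in C_c^\infty(0,\infty)$, the cuspidal representation generated by $u$ contains a smooth vector $u_W$ such that
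\begin{equation}
u_W(\n(x)\sa(y))=\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}W(ny)e(nx),\qquad
\|u_W\|^2\ll\kappa^\eps\int_0^\infty|W(y)|^2\frac{dy}y.
\end{equation}
The right derivatives act on $W$ by
\begin{equation}\label{kir}
\be=2\pi iy,\qquad \bh=y\frac d{dy},\qquad
\bff=-\frac1{2\pi iy}\bigl((\bh-\hf)^2+\kappa^2\bigr).
\end{equation}
The analogous vectors $(u_0)_W$ exist and belong to $\mathcal C$, with bounds depending only on $u_0$ and on the support and derivatives of $W$.
\end{lemma}

\pf This is the Kirillov model; see \cite{BH}. The square of the norm is a constant multiple of $L(1,\mathrm{sym}^2u)\int|W|^2dy/y$, and $L(1,\mathrm{sym}^2u)\ll\kappa^\eps$ by \cite{Li}. The formula for $\bff$ says that the Casimir operator $\bh^2-\bh+\be\bff$ has the eigenvalue $-\frac14-\kappa^2$. The last assertion holds because, in a fixed cuspidal representation, the supremum of a smooth vector is bounded by a Sobolev norm.
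\medskip

For $\Phi$ on $X_q$, the function $\Phi^{(k)}(g)=\Phi(\sa(k)g)$ lives on $X_{kq}$. For $(k,q)=1$ put
\begin{equation}\label{Mk}
M_k\Phi(g)=\frac1{\psi(k)}\sum_{\substack{ad=k,\ b\bmod d\\(a,b,d)=1}}
\Phi\left(\mat ab0d g\right),\qquad
T_k=\frac1{\sqrt k}\sum_{d^2\mid k}\psi(k/d^2)M_{k/d^2}.
\end{equation}
The $T_k$ are the usual Hecke operators, and they satisfy the relation \eqref{hecke}. The $M_k$ are self-adjoint contractions, are multiplicative in $k$, and commute with right translations. We have $\langle M_k\Phi,\Phi'\rangle=\langle\Phi^{(k)},\Phi'\rangle$. Counting paths in the tree of lattices at $p$ gives
\begin{equation}\label{Msq}
M_p^2=\frac{1+pM_{p^2}}{p+1},\qquad
M_{p^2}^2=\frac{1+(p-1)M_{p^2}+p^2M_{p^4}}{p(p+1)}.
\end{equation}
Since $\theta>7/64$, the theorem of Kim and Sarnak \cite{KS} shows that, on functions of mean zero,
\begin{equation}\label{KS}
\|T_k\|\ll k^\theta,\qquad\|M_k\|\ll k^{\theta-1/2}.
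\end{equation}

\begin{lemma}
For $\phi_1,\phi_2\in\mathcal C$ put $[\phi_1,\phi_2]_q=\phi_1^{(q)}\overline{\phi_2}$. Its mean is $O(q^{\theta-1/2})$. If $(m,q)=1$, then
\begin{equation}\label{rec}
\bigl\langle M_m[\phi_1,\phi_2]_q,[\phi_1,\phi_2]_q\bigr\rangle
=\bigl\langle M_q[\phi_1,\phi_1]_m,[\phi_2,\phi_2]_m\bigr\rangle.
\end{equation}
\end{lemma}

\pf The mean is $\langle M_q\phi_1,\phi_2\rangle$, to which \eqref{KS} applies. Each side of \eqref{rec} is the mean over $X_{mq}$ of $\phi_1^{(mq)}\overline{\phi_2^{(m)}}\,\overline{\phi_1^{(q)}}\phi_2$. This identity is the period form, used by Zacharias \cite{Za}, of the reciprocity between level and twist of Blomer and Khan \cite{BK1}.

\begin{lemma}
Let $\mathcal O$ be the order of integral matrices whose lower left entry is divisible by $q$, and $\mathcal O(k)$ the set of its elements of determinant $k\ge1$. Put
\[
U_k\Phi(g)=\sum_{\alpha\in\Gamma_0(q)\backslash\mathcal O(k)/\{\pm1\}}\Phi(\alpha g).
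\]
If $k_0\mid q^\infty$ and $(k,q)=1$, then $U_{k_0k}=\sqrt k\,U_{k_0}T_k$ and $\|U_{k_0}\|\ll k_0^{1+\eps}$.
\end{lemma}

\pf The cosets correspond to the principal left ideals of $\mathcal O$ of reduced norm $k$. By strong approximation every locally principal left ideal is principal \cite[Chapter 28]{Vo}. Hence the cosets factor prime by prime, which gives the identity.

The norm of $U_{k_0}$ is at most the number of cosets. For $p\mid q$ give $\mathcal O_p$ additive measure $1$. For any $r$, the proportion of pairs $a,d$ with $ad\equiv r\bmod p^j$ is at most $(j+1)p^{-j}$. So the elements with determinant divisible by $p^j$ have at most this measure. If $p^j\,\|\det\alpha$, the coset $\mathcal O_p^\times\alpha$ has measure $(1-1/p)^2p^{-2j}$. There are therefore at most $4(j+1)p^j$ such cosets, and the lemma follows.

\section{Basic inequalities}

Our first estimate concerns twisted averages along short pieces of horocycles, and will be used in Section 5. The other two prepare for Section 6.

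\begin{lemma}
Let $M\ge1$, $0<\xi\ll1$, and let $\rho$ be smooth and supported in $[0,1]$. For smooth $\Phi$ on $X_q$ put
\[
I_\rho\Phi(g)=\frac1M\int\Phi(g\n(v)\sa(\xi))e^{2iv}\rho(v/M)\,dv.
\]
Then, for $0\le l\le1$ and $0\le j\le2$, uniformly in $q$,
\begin{equation}\label{Irho}
\|\bh^l\bff^jI_\rho\Phi\|\ll M^{l+2j}\bigl(M^{-1/2}\xi^{1/6}+M^{-6}\bigr)\|\rho\|_{C^9}S_5(\Phi).
\end{equation}
\end{lemma}

\pf We have $\mathrm{Ad}(\n(-v))\bh=\bh+v\be$ and $\mathrm{Ad}(\n(-v))\bff=\bff-2v\bh-v^2\be$. At the point $g\n(v)$ the operator $\be$ is $\partial/\partial v$. Integration by parts therefore gives
\[
\bh I_\rho\Phi=I_\rho\bh\Phi+MI_{\rho_1}\Phi,\qquad
\bff I_\rho\Phi=\xi I_\rho\bff\Phi+MI_{\rho_2}\bh\Phi+M^2I_{\rho_3}\Phi,
\]
where $\rho_1=-(2i+M^{-1}\partial_z)(z\rho)$, $\rho_2=-2z\rho$ and $\rho_3=(2i+M^{-1}\partial_z)(z^2\rho)$. So it is enough to treat $l=j=0$, with the norms $\|\rho\|_{C^6}$ and $S_2(\Phi)$. We may assume that $\|\rho\|_{C^6}=1$.

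Let $R$ denote right translation, and define the spectral measure $\mu_\Phi$ by $\langle R(\n(v))\Phi,\Phi\rangle=\int e^{iv\omega}d\mu_\Phi(\omega)$. As $\n(v)\sa(\xi)=\sa(\xi)\n(v/\xi)$, we have
\[
\|I_\rho\Phi\|^2\ll\int\bigl(1+M|2+\omega/\xi|\bigr)^{-12}d\mu_\Phi(\omega).
\]
Also $\xi\partial_\xi I_\rho\Phi=I_\rho\bh\Phi$. Hence $\|I_\rho\Phi\|^2$ is bounded by a constant times the average of $\|I_\rho\Phi\|^2+\|I_\rho\bh\Phi\|^2$ over parameters $\xi'\in[\xi,2\xi]$. The average of the last integrand is $O(M^{-1})$ if $\xi\le|\omega|\le6\xi$, and $O(M^{-12})$ otherwise.

It remains to show that $\mu_\Phi\{\xi\le|\omega|\le6\xi\}\ll\xi^{1/3}S_1(\Phi)^2$, and to apply this also to $\bh\Phi$. Here we may subtract the mean of $\Phi$. Selberg's eigenvalue bound $3/16$ and \cite{CHH} then give
\[
\langle R(\n(v))\Phi,\Phi\rangle\ll(1+|v|)^{-1/3}S_1(\Phi)^2,
\]
uniformly in $q$. We integrate this against $\xi\max(0,1-6\xi|v|)$, whose Fourier transform is non-negative, and is $\gg1$ for $|\omega|\le6\xi$. The required bound follows.
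\medskip

Let $\Pi_q$ be the projection of $L^2(X_q)$ onto the part of the continuous spectrum attached to the trivial Dirichlet character.

\begin{lemma}
Fix $w\in C_c^\infty(0,\infty)$, and for $Y\ge1$ put
\[
\omega_Y(m)=\frac{\psi(m)}m\sum_{d\ge1}d^{-2}w(md^2/Y).
\]
Then, for smooth $\Phi$ on $X_q$,
\begin{equation}\label{PV}
\begin{split}
\sum_{(m,q)=1}&\omega_Y(m)\langle M_m\Phi,\Phi\rangle\\
&\ll(qY)^\eps\Bigl\{Y|\langle\Phi,1\rangle|^2+Y^{1/2}\|\Pi_q\Phi\|^2+(q/Y)^{1/2}S_2(\Phi)^2\Bigr\}.
\end{split}
\end{equation}
\end{lemma}

\pf By \eqref{Mk}, the operator on the left is
\[
\sum_{d\mid q^\infty}d^{-2}\sum_{(k,q)=1}w(kd^2/Y)k^{-1/2}T_k.
\]
It is $O(Y)$ on the constants. It is $O(Y^{1/2+\eps})$ on the range of $\Pi_q$, where $T_k$ is bounded by the divisor function.

Every other representation $\pi$ in the spectrum is either cuspidal, or has $L(s,\pi)=L(s+\nu,\chi)L(s-\nu,\bar\chi)$ with $\chi$ primitive and non-trivial. In both cases $L(s,\pi)$ is entire and its conductor $q_\pi$ divides $q$. Write $\nu^2-\frac14$ for the Casimir eigenvalue. The functional equation and the bound at the edge of the critical strip \cite{Li} give, on $\Re s=-\eps$,
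\[
L(s,\pi)\ll\bigl(q_\pi(1+|\nu|+|s|)^2\bigr)^{1/2+\eps}.
\]
Removal of the Euler factor at $p\mid q$ costs $O(p^\eps)$ if $p\mid q_\pi$, and $O(p^{\theta+\eps})$ otherwise. So the series with these factors removed satisfies the same bound with $q$ in place of $q_\pi$. By Mellin inversion, the sum over $k$ is $O((qd^2/Y)^{1/2}(qd)^\eps(1+|\nu|)^2)$ on $\pi$. We sum over $d$, and absorb the power of $1+|\nu|$ by means of the Casimir operator.

\begin{lemma}
Let $p_1,p_2$ be distinct primes in $[P,2P]$, let $q=p_1^2p_2^2$, and let $\phi\in\mathcal C$. Then
\begin{equation}
\|\Pi_q[\phi,\phi]_q\|\ll P^{2\theta-1}.
\end{equation}
\end{lemma}

\pf We may assume that $P$ is large. For $d\mid q$ let $E_d$ be the space of all $h^{(d)}$ with $h\in L^2(X_1)$ of mean zero. By the local theory of oldforms \cite{Ca}, the range of $\Pi_q$ lies in the closure of $\sum_dE_d$. For $d_1\ne d_2$,
\[
\langle h_1^{(d_1)},h_2^{(d_2)}\rangle=\langle M_{d_1d_2/(d_1,d_2)^2}h_1,h_2\rangle
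\ll P^{\theta-1/2}\|h_1\|\|h_2\|.
\]
The nine spaces are thus nearly orthogonal, and it suffices to bound the projection onto each of them.

A point $g\in X_q$ determines the chain of lattices $\Lambda_d=\mathbb Z^2\mat d001g$, $d\mid q$, and $[\phi,\phi]_q(g)=\phi(\Lambda_q)\overline{\phi(\Lambda_1)}$. Given $\Lambda_d$, choose independently a cyclic superlattice $\Lambda_1$ of index $d$ and a cyclic sublattice $\Lambda_q$ of index $q/d$. The pairs that come from $X_q$ are those for which $\Lambda_1/\Lambda_q$ is cyclic, and they form a proportion $1+O(1/P)$ of all pairs. So the conditional expectation of $[\phi,\phi]_q$, given $\Lambda_d$, is
\[
M_{q/d}\phi\cdot\overline{M_d\phi}+O(1/P).
\]
One of $d$ and $q/d$ is at least $P^2$. We apply \eqref{KS} to the corresponding factor and bound the other by its supremum.

\section{Reduction}

We begin the proof of Theorem 3. We may assume that $N\ge1/16$ and that $Q$ is large. Note that $t\le Q\ll t^2$. Let $\delta>0$ be small in terms of $\eps$, and put
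\begin{equation}
Z=(Q+N)^\delta,\qquad C=(Q+N)Z,\qquad P=C^{1/13}.
\end{equation}
Powers of $Z$ with absolute exponents will be absorbed into $C^\eps$. Fix an integer $J>10/\delta$ and a real smooth function $\rho$, supported in $[-\hf,\hf]$, with integral $1$ and with vanishing moments of orders $1,\dots,J$. Put $\sigma(z)=Zz\rho(Z\log z)$, which is supported in $[\hf,2]$, and define
\begin{equation}
\begin{gathered}
f(\n(x)\sa(y)\nb(s))=(C/N)^{1/2}\sigma(Ny)\rho(Cs)y^{-it},\\
F(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}f(\gamma g),\qquad \Xi=F\phi.
\end{gathered}
\end{equation}
The sum defining $F$ has $O(N)$ non-zero terms at each point.

\medskip
Let $W(y)=y^{-it}W_0(y)$, where $W_0\in C_c^\infty(0,\infty)$ is fixed and equals $1$ on $[1,16]$. By \eqref{kir}, the effect of $\bff$ on $W$ is to replace $W_0$ by
\[
-(2\pi iy)^{-1}(\bh-\hf-it+i\kappa)(\bh-\hf-it-i\kappa)W_0.
\]
Hence $\|\bff^ju_W\|\ll_jQ^j\kappa^\eps$. This is where the drop of the conductor enters. Put
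\[
B(y,s)=y^{it}\int_0^1(u_W\bar\phi)(\n(x)\sa(y)\nb(s))\,dx.
\]
The left side of \eqref{main} is $B(1/N,0)$, and unfolding gives
\[
V\langle u_W,\Xi\rangle=(N/C)^{1/2}\iint B(e^{r/Z}/N,s/C)\rho(r)\rho(s)\,dr\,ds.
\]
We apply Taylor's formula in $s$ and use the vanishing moments. The error in replacing $s/C$ by $0$ is $\ll C^{1-J}ZN^{-1}\int|\bff^J(u_W\bar\phi)|\,dg$, the integral being over $0\le x\le1$, $\hf\le Ny\le2$, $|s|\le1/C$. This region covers $X_1$ at most $O(N)$ times, so the error is $O(C^3Z^{-J})$. Since $(y\partial_y)^JB(y,0)\ll N$, we may then replace $r$ by $0$ with no larger error. Therefore
\begin{equation}\label{period}
B(1/N,0)=V(C/N)^{1/2}\langle u_W,\Xi\rangle+O(1/C).
\end{equation}

Let $m(k)$ be the eigenvalue of $M_k$ on $u_W$. By \eqref{Msq}, for each prime $p$ at least one of $p^{1/2}|m(p)|$ and $p|m(p^2)|$ is $\ge\hf$. We can thus choose $j\in\{1,2\}$ and a set $\mathcal P$ of $\gg P/\log P$ primes in $[P,2P]$ on which $p^{j/2}|m(p^j)|\ge\hf$. With
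\[
A=\sum_{p\in\mathcal P}\mathrm{sgn}(m(p^j))\,p^{j/2}M_{p^j},
\]
we get $\langle u_W,\Xi\rangle\ll C^\eps P^{-1}\|A\Xi\|$. In view of \eqref{period}, Theorem 3 will follow from
\begin{equation}\label{goal}
\|A\Xi\|^2\ll PC^\eps.
\end{equation}
Put $D(q)=\sqrt q\,\langle M_q\Xi,\Xi\rangle$. By \eqref{Msq},
\begin{equation}\label{expand}
\|A\Xi\|^2\ll\sum_{p_1\ne p_2}|D(p_1^jp_2^j)|+\sum_p\bigl(|D(1)|+|D(p^2)|+|D(p^4)|\bigr).
\end{equation}
Here and in the next two sections $p,p_1,p_2$ run over all primes in $[P,2P]$.

\medskip
Let $q$ be one of the levels in \eqref{expand}, and put $\Phi_q=[\phi,\phi]_q$. Regrouping the four factors, we have
\begin{equation}\label{regroup}
D(q)=\frac{\sqrt q}{V\psi(q)}\int_{X_q}F^{(q)}\overline F\,\Phi_q\,dg.
\end{equation}
Regard $f$ as an even function of the bottom row:
\[
f(c,d)=(C/N)^{1/2}\sigma(N/d^2)\rho(Cc/d)|d|^{2it}.
\]
Then
\[
F^{(q)}(g)\overline{F(g)}=\frac14\sum_{(a,b)=(c,d)=1}\overline{f((a,b)g)}\,f\bigl(q^{-1/2}(qc,d)g\bigr).
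\]
This is a sum over matrices $\mat ab{qc}d\in\mathcal O$. We write $D(q)=D_0(q)+D_1(q)$, where $D_0(q)$ is the contribution of the singular ones.

Let us dispose of $D_0$. Put $h=f\phi$. The integrand in \eqref{regroup} is the sum of $h(\gamma_2\sa(q)g)\overline{h(\gamma_1g)}$ over $\gamma_1,\gamma_2\in\Gamma_\infty\backslash\Gamma$. The singular terms are those for which $\gamma_2\mat q001\gamma_1^{-1}$ is upper triangular. Unfolding, we get
\[
D_0(q)=\frac{\sqrt q}{V\psi(q)}\int_{\Gamma_\infty\backslash G}
\sum_{\substack{ad=q,\ b\bmod d\\(a,b,d)=1}}h\left(\mat ab0dg\right)\overline{h(g)}\,dg.
\]
Let $\beta_n$ be the integral over $\Gamma_\infty\backslash G$ of the squared modulus of the $n$th Fourier component of $h$ in $x$. We remove the condition $(a,b,d)=1$ by M\"obius inversion, with the variable $r$, sum over $b$, and apply Cauchy's inequality. The result is
\begin{equation}\label{D0}
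D_0(q)\ll\sum_{\substack{r^2ad=q\\1/4\le a/d\le4}}\frac1r\sum_{n\in\mathbb Z}(\beta_{na}\beta_{nd})^{1/2},
\end{equation}
the restriction on $a/d$ being due to the support of $\sigma$.

Now $\int_{\Gamma_\infty\backslash G}|f|^2dg\ll Z$, and $\phi$ and $y\partial_x\phi$ are bounded on the support of $f$. Moreover, by \eqref{phi}, the constant term of $\phi$ vanishes at $s=0$, and so is $O(1/C)$ on that support. Hence
\[
\sum_n\bigl(1+(n/N)^2\bigr)\beta_n\ll Z,\qquad\beta_0\ll Z/C^2.
\]
It follows that $D_0(q)\ll Z$ in every case. For $q=p_1^jp_2^j$, the terms of \eqref{D0} with $r>1$ are $O(Z/P)$. Those with $r=1$ have $a,d>1$, and are at most $\sum_n(\beta_{np_1}+\beta_{np_2})$. A non-zero integer $n$ has $O(\log2|n|)$ prime factors, so $\sum_p\sum_n\beta_{np}\ll C^\eps$. The total contribution of $D_0$ to \eqref{expand} is therefore $O(PC^\eps)$.

\medskip
We pass to $D_1$. As $f$ is even, we may restrict to positive determinants and double. We remove the two coprimality conditions by M\"obius inversion and unfold. With $g_1,g_2$ denoting the rows of $g$, this gives
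\begin{equation}\label{D1}
D_1(q)=\frac{\sqrt q}{V\psi(q)}\sum_{d_1,d_2,l\ge1}\mu(d_1)\mu(d_2)
\int_G\overline{f(d_1\sqrt l\,g_1)}\,f\bigl(d_2\sqrt{l/q}\,g_2\bigr)U_l\Phi_q(g)\,dg.
\end{equation}
Here we have used the fact that $\alpha\mapsto l\alpha^{-1}$ permutes $\mathcal O(l)$ and exchanges left and right cosets. The sum is finite, by \eqref{range} below. In our coordinates $g_1=y^{-1/2}(y+xs,x)$ and $g_2=y^{-1/2}(s,1)$.

Write $l=k_0k$ with $k_0\mid q^\infty$ and $(k,q)=1$. Insert a dyadic partition of unity $\sum_Kw_0(k/K)$, with $w_0$ supported in $[1,4]$, and separate the two signs of $x$. Put
\[
x_0=\pm\frac{d_2}{d_1\sqrt q},\qquad y_0=\frac{k_0Kd_2^2}{Nq},
\]
and, for positive $X,Y,z$,
\[
w(X,Y,z)=\frac{Xz}Y\,w_0(z)\,\sigma\Bigl(\frac Yz\Bigr)\sigma\Bigl(\frac Y{zX^2}\Bigr)
\rho\Bigl(Cs+\frac{Cy_0}{x_0}\frac YX\Bigr).
\]
By Lemma 3, the part of \eqref{D1} belonging to $d_1,d_2,k_0,K$ and the chosen sign is
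\begin{equation}\label{piece}
\begin{split}
\frac{q\,\mu(d_1)\mu(d_2)}{V\psi(q)d_1d_2}\int C\rho(Cs)\sum_{(k,q)=1}\iint&
\Bigl|\frac x{x_0}\Bigr|^{-2it}w\Bigl(\frac x{x_0},\frac y{y_0},\frac kK\Bigr)\\
&\times\frac{U_{k_0}T_k\Phi_q}{k_0\sqrt k}(\n(x)\sa(y)\nb(s))\frac{dx\,dy}{|x|y}\,ds.
\end{split}
\end{equation}
On the support of $w$ we have $X,Y\in[1/8,8]$. The expression vanishes unless $y_0\ll|x_0|/C$. Since $N\le C$, this forces
\begin{equation}\label{range}
k_0Kd_1d_2\ll\sqrt q,\qquad\text{and hence}\qquad 1/q\ll|x_0|\ll1.
\end{equation}

Finally, Mellin inversion gives $w(X,Y,z)=\int w_\tau(X,Y)z^{i\tau}d\tau$, where $\|w_\tau\|_{C^{11}}\ll Z^{O(1)}(1+\tau^2)^{-1}$. The sum over $k$ then becomes the operator
\begin{equation}
B_{K,\tau}=\sum_{\substack{K\le k\le4K\\(k,q)=1}}k^{-1/2+i\tau}T_k.
\end{equation}
Two tasks remain: to bound the integral over $x,y$ in terms of a norm of $B_{K,\tau}\Phi_q$, and to bound this norm.

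\section{Horocycle integrals}

To estimate the inner integral in \eqref{piece}, we cut the horocycles into short arcs, obtain square root cancellation on an average arc from Lemma 4, and count near coincidences of arcs in $X_q$. The averaging device is that of Venkatesh \cite{Ve}. The combination of twisted horocycle averages with rescaled Sobolev inequalities and close returns appears in the work of Flaminio, Forni and Tanis \cite{FFT}. The count is a form of the second spacing problem of Bombieri and Iwaniec \cite{BI}, which also underlies Jutila's method \cite{Ju}. What matters for us is the dependence on the level.

\begin{lemma}
Let $t$ be large, and suppose that
\[
1\le q\le t^{3/4},\qquad t^{-3}\le\eta\le t^{-1},\qquad
1/q\ll|x_0|\ll1,\qquad0<y_0\ll\eta|x_0|.
\]
Let $w$ be smooth and supported in $[1/8,8]^2$. Then, for any smooth $\Phi$ on $X_q$,
\begin{equation}\label{horo}
\iint\Phi(\n(x)\sa(y))|x|^{\pm2it}w\Bigl(\frac x{x_0},\frac y{y_0}\Bigr)\frac{dx\,dy}{|x|y}
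\ll t^\eps(q\eta)^{1/6}\|w\|_{C^{11}}S_5(\Phi).
\end{equation}
\end{lemma}

\pf Using complex conjugation, and conjugation by $\mat{-1}001$, we may assume that the exponent is $2it$ and that $x_0>0$. Put
\[
M=(t/q)^{1/3},\qquad\text{so that}\quad t^{1/12}\le M\le t^{1/3}.
\]
Fix a smooth $\rho_0$, supported in $[0,1]$, with integral $1$. Replace $x$ by $x(1+v/t)$ in \eqref{horo}, and average over $v$ with the weight $M^{-1}\rho_0(v/M)$. Then substitute $y=\xi x/t$, noting that
\[
\n(x+xv/t)\sa(\xi x/t)=\n(x)\sa(x/t)\n(v)\sa(\xi).
\]
Here $x$ lies in $\mathcal I=[x_0/16,8x_0]$, and $\xi\asymp ty_0/x_0\ll t\eta$. Apply Mellin inversion in the first argument of $w$. The transform is $O(\|w\|_{C^{11}}(1+|\tau|)^{-11})$, and the $v$-integral becomes $\Psi(\n(x)\sa(x/t))$, where $\Psi=I_{\rho_\tau}\Phi$ and
\[
\rho_\tau(z)=\rho_0(z)(1+Mz/t)^{2it+i\tau}e^{-2iMz}.
\]
Since $M^2\le t$, we have $\|\rho_\tau\|_{C^9}\ll(1+|\tau|)^9$. Put
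\[
\Psi^*=\sum_{l\le1,\ j\le2}M^{-l-2j}|\bh^l\bff^j\Psi|.
\]
As $M^{-6}\le t^{-1/2}\le(q\eta)^{1/6}$, Lemma 4 gives $\|\Psi^*\|\ll(1+|\tau|)^9(q\eta)^{1/6}S_5(\Phi)$. It is thus enough to prove that
\begin{equation}\label{restr}
\int_{\mathcal I}|\Psi(\n(x)\sa(x/t))|\frac{dx}x\ll t^\eps\|\Psi^*\|.
\end{equation}

Consider the tube
\[
\mathcal T=\{\n(x)\sa(xe^r/t)\nb(s):\ x\in\mathcal I,\ 0\le r\le M^{-1},\ 0\le s\le M^{-2}\}\subset G.
\]
On it $dg=te^{-r}x^{-1}dx\,dr\,ds$, so its measure is $|\mathcal T|\asymp t/M^3=q$. The derivatives in $s$ and $r$ are $\bff$ and $\bh-s\bff$. By Sobolev's inequality on the $(r,s)$-rectangle, the left side of \eqref{restr} is $\ll|\mathcal T|^{-1}\int_{\mathcal T}\Psi^*dg$. We fold this integral onto $X_q$ and apply Cauchy's inequality, getting
\[
\int_{\mathcal T}\Psi^*dg\ll\psi(q)^{1/2}\|\Psi^*\|
\Bigl(\sum_{\gamma\in\Gamma_0(q)}|\mathcal T\cap\gamma^{-1}\mathcal T|\Bigr)^{1/2}.
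\]
So \eqref{restr} will follow from
\begin{equation}\label{overlap}
\sum_{\gamma\in\Gamma_0(q)}|\mathcal T\cap\gamma^{-1}\mathcal T|\ll t^\eps|\mathcal T|.
\end{equation}

Let $\gamma=\mat abcd$ and $g=\n(x)\sa(y)\nb(s)$. The coordinates of $\gamma g$ are
\[
x'=\frac{ax+b}{cx+d},\qquad y'=\frac y{(cx+d)^2},\qquad s'=s+\frac{cy}{cx+d}.
\]
Suppose that $g$ and $\gamma g$ are both in $\mathcal T$. Comparing $y$ with $y'$, $s$ with $s'$, and $y/x$ with $y'/x'$, we find that
\begin{equation}\label{cond}
|cx+d|\asymp1,\qquad cx_0\ll\frac t{M^2},\qquad
H(x):=\frac{(ax+b)(cx+d)}x\in[e^{-1/M},e^{1/M}].
\end{equation}
If $bc=0$, we may take $a=d=1$. Then $b\ll x_0\ll1$ and $c\ll1/x_0\ll q$. As $q\mid c$, there are $O(1)$ such $\gamma$, and their contribution is admissible.

Now let $n=bc\ne0$. Then $|c|x_0\ge qx_0\gg1$. Hence $d\ll|c|x_0$, and also $a=cx'+(cx+d)^{-1}\ll|c|x_0$. It follows that
\[
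q\mid n,\qquad n=ad-1\ll t^2/M^4.
\]
For $n\ne-1$ the divisor bound leaves $O(t^\eps)$ choices of $\gamma$. For $n=-1$ we have $|c|=1$ and $a,d\ll1$, which leaves $O(1)$ choices. A calculation gives
\[
(xH'(x))^2=(H(x)-1)^2-4nH(x).
\]
Thus $|xH'(x)|\gg|n|^{1/2}$ wherever the last condition in \eqref{cond} holds. Since $H'$ has at most one positive zero, that condition confines $\log x$ to a set of measure $O(M^{-1}|n|^{-1/2})$. These $\gamma$ therefore contribute to \eqref{overlap}
\[
\ll t^\eps|\mathcal T|\sum_{\substack{0<|n|\ll t^2/M^4\\q\mid n}}\frac1{M|n|^{1/2}}
\ll t^\eps|\mathcal T|\frac t{qM^3}=t^\eps|\mathcal T|,
\]
and the lemma is proved.
\medskip

We apply the lemma to \eqref{piece} with $\eta=1/C$. For small $\delta$ we have $t\le C\le t^{11/5}$, so $q\le16C^{4/13}\le t^{3/4}$; the conditions on $x_0,y_0$ were checked at \eqref{range}. Right translation by $\nb(s)$ changes $S_5$ by a bounded factor, and $U_{k_0}/k_0$ is controlled by Lemma 3. After summing over $d_1,d_2,k_0$, we obtain
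\begin{equation}\label{D1bound}
D_1(q)\ll C^\eps\Bigl(\frac qC\Bigr)^{1/6}\sum_{K\ll\sqrt q}\int_{-\infty}^\infty
S_5(B_{K,\tau}\Phi_q)\frac{d\tau}{1+\tau^2}.
\end{equation}

Each derivative of $\Phi_q$ is a sum of functions $[\phi_1,\phi_2]_q$, with $\phi_1,\phi_2$ derivatives of $\phi$. Separating the mean and using \eqref{KS} and Lemma 2, we get
\begin{equation}\label{crude}
S_5(B_{K,\tau}\Phi_q)\ll K^{1/2+\theta}+Kq^{\theta-1/2}\ll q^{1/4+\theta/2}.
\end{equation}
Hence $D_1$ contributes $O(P^{8/3+2\theta}C^{\eps-1/6})$ to the second sum in \eqref{expand}. When $j=1$ it contributes $O(P^{17/6+\theta}C^{\eps-1/6})$ to the first. Both are $O(PC^\eps)$, because $C^{1/6}=P^{13/6}$. Only the levels $p_1^2p_2^2$ are left.

\section{Square levels}

For the remaining levels \eqref{crude} gives $P^{1+2\theta}$. We shall replace this by $P^{1/2+\eps}$ on average.

\begin{lemma}
Let $\phi_1,\phi_2\in\mathcal C$ and $K\ll P^2$. Let the numbers $c_k$ be independent of $p_1,p_2$, with $|c_k|\le1$. Then
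\begin{equation}\label{square}
\sum_{p_1\ne p_2}\Bigl\|\sum_{\substack{k\le K\\(k,p_1p_2)=1}}\frac{c_k}{\sqrt k}\,
T_k[\phi_1,\phi_2]_{p_1^2p_2^2}\Bigr\|^2\ll P^{3+\eps}.
\end{equation}
\end{lemma}

\pf We expand the square. By \eqref{hecke} and \eqref{Mk},
\[
\frac{T_{k_1}T_{k_2}}{\sqrt{k_1k_2}}
=\sum_{d\mid(k_1,k_2)}\ \sum_{md^2r^2=k_1k_2}\frac{\psi(m)}{m}\frac{M_m}{dr^2}.
\]
For given $m$, the sum of these coefficients over $k_1,k_2\le K$ and $d,r$ is $O(P^\eps)$. For given $k_1,k_2,m$, the identity \eqref{rec} turns the sum over the primes into
\begin{equation}\label{swap}
\sum_{\substack{p_1\ne p_2\\(p_1p_2,k_1k_2)=1}}
\bigl\langle M_{p_1^2}[\phi_1,\phi_1]_m,M_{p_2^2}[\phi_2,\phi_2]_m\bigr\rangle.
\end{equation}
For $\varphi\in\mathcal C$ put
\[
\mathcal V_\varphi(m)=\Bigl\|\sum_{p\nmid m}M_{p^2}[\varphi,\varphi]_m\Bigr\|^2
+\sum_{p\nmid m}\bigl\|M_{p^2}[\varphi,\varphi]_m\bigr\|^2.
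\]
Only $O(1)$ of our primes divide $k_1k_2$. Adding and subtracting the terms $p_1=p_2$, we see that \eqref{swap} is $\ll\mathcal V_{\phi_1}(m)+\mathcal V_{\phi_2}(m)$. It therefore suffices to show that
\begin{equation}\label{Vsum}
\sum_{m\ll P^4}\mathcal V_\varphi(m)\ll P^{3+\eps}.
\end{equation}
The coefficients $c_k$ have now disappeared and the terms are non-negative. So we are free to attach to $m$ a weight of our own choice.

Small $m$ can be treated directly. By \eqref{KS} and Lemma 2,
\[
\|M_{p^2}[\varphi,\varphi]_m\|\ll P^{2\theta-1}+m^{\theta-1/2}.
\]
Hence $\mathcal V_\varphi(m)\ll P^{4\theta}+P^2m^{2\theta-1}$, and the terms $m\le P^2$ contribute $O(P^{2+4\theta})$ to \eqref{Vsum}.

Next let $Y\le m\le2Y$ with $P^2\le Y\ll P^4$. In Lemma 5 take $w\ge0$ with $w\ge1$ on $[1,2]$. Then this part of \eqref{Vsum} is at most $\sum_m\omega_Y(m)\mathcal V_\varphi(m)$. We expand the squares, use \eqref{Msq}, and apply \eqref{rec} in the reverse direction. Writing
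\[
\mathcal R(q)=\sum_{(m,q)=1}\omega_Y(m)\bigl\langle M_m[\varphi,\varphi]_q,[\varphi,\varphi]_q\bigr\rangle,
\]
we find that
\begin{equation}\label{back}
\sum_m\omega_Y(m)\mathcal V_\varphi(m)\ll\sum_{p_1\ne p_2}|\mathcal R(p_1^2p_2^2)|
+\sum_p\Bigl(|\mathcal R(p^4)|+\frac{|\mathcal R(p^2)|}P+\frac Y{P^2}\Bigr).
\end{equation}
The last term comes from the identity operator in \eqref{Msq}, estimated trivially.

Now $S_2([\varphi,\varphi]_q)\ll1$. Lemmas 2, 5 and 6 give
\[
\mathcal R(p_1^2p_2^2)\ll P^\eps\bigl(YP^{8\theta-4}+Y^{1/2}P^{4\theta-2}+P^2Y^{-1/2}\bigr)\ll P^{1+\eps},
\]
since $8\theta<1$. For the other two levels we bound the projection $\Pi_q$ trivially, and get
\[
\mathcal R(p^4)\ll P^{2+\eps},\qquad\mathcal R(p^2)\ll P^{2+4\theta+\eps}.
\]
So the right side of \eqref{back} is $O(P^{3+\eps})$. This proves \eqref{Vsum} and the lemma.
\medskip

By Lemma 8 and Cauchy's inequality, uniformly in $\tau$ and $K\ll P^2$,
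\[
\sum_{p_1\ne p_2}S_5\bigl(B_{K,\tau}\Phi_{p_1^2p_2^2}\bigr)\ll P^{5/2+\eps}.
\]
Inserting this into \eqref{D1bound}, we obtain
\begin{equation}\label{last}
\sum_{p_1\ne p_2}|D_1(p_1^2p_2^2)|\ll C^\eps(P^4/C)^{1/6}P^{5/2}=PC^\eps.
\end{equation}
All terms of \eqref{expand} have now been estimated. This establishes \eqref{goal}, and with it Theorem 3.

\section{Critical values}

We first prove Theorem 2. By conjugation we may assume that $t\ge\kappa/2$. We use the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}; if $u=u_0$, its polar term is $O(1)$. After a dyadic partition it gives
\[
L(\hf+it,u\otimes u_0)\ll1+Q^\eps\sup_{N,W}\Bigl|\sum_n\frac{\lambda(n)\lambda_0(n)}{n^{1/2+it}}W(n/N)\Bigr|,
\]
where $N\le Q^{1+\eps}$, and $W$ is supported in $[1,4]$ with $W^{(j)}\ll_j1$. Put $W_1(y)=y^{1/2}\overline{W(y)}$ and $\phi=(u_0)_{W_1}$. Then $\overline{\phi_n(1/N)}=N^{-1/2}\lambda_0(n)W(n/N)$, and Theorem 3 shows that the sum is $O(Q^{6/13+\eps})$. Theorem 2 follows.

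\medskip
For Theorem 1 we should like to replace $u_0$ by the Eisenstein series whose coefficients are the divisor function. That series is unbounded, however. We shall use a bounded wave packet instead, which controls the expression $LL''-(L')^2$ for a smoothed partial sum $L(x)$. A maximum argument will then recover $L^2$.

By \eqref{JM}, the function $|L(\hf+it,u)|Q(t)^{-3/13}$ tends to $0$ as $|t|\to\infty$. It is even, so it attains its maximum at some $t\ge0$. We fix this $t$, and have to show that the maximum is $O(\kappa^\eps)$. This follows from \eqref{JM} unless $\kappa/2\le t\le2\kappa$. We may also assume that $\kappa$ is large and that the maximum exceeds $1$.

Let $\delta>0$ be small, and put $\Lambda=\log Q$. The approximate functional equation supplies a weight $w$, supported in $[1,4]$ with $w^{(j)}\ll_j1$, and a point $x_1$, such that the function
\[
L(x)=e^{-x/2}\sum_n\lambda(n)n^{-it}w(ne^{-x})
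\]
satisfies
\begin{equation}\label{afe}
L(\hf+it,u)\ll\Lambda|L(x_1)|,\qquad-1\le x_1\le\hf(1+\delta)\Lambda.
\end{equation}
In the other direction, with $\tilde w$ the Mellin transform of $w$,
\[
L(x)=\frac1{2\pi}\int_{-\infty}^\infty L(\hf+it+i\tau,u)\tilde w(\hf+i\tau)e^{i\tau x}d\tau.
\]
Since $Q(t+\tau)\le Q(t)(1+|\tau|)^2$, our choice of $t$ implies that $L(x)\ll|L(\hf+it,u)|\ll\Lambda|L(x_1)|$ for every $x$.

Put $X=(\hf+\delta)\Lambda$, and consider on $[-2,X]$ the function
\[
\log|L(x)|+\delta(X-x)^2/\Lambda.
\]
It is $-\infty$ at $x=-2$. It is larger at $x_1$ than at $X$, because the second term is at least $\delta^3\Lambda/4$ at $x_1$. So it has its maximum at an interior point $x_2$, where $L(x_2)\ne0$ and
\[
\Re\frac{LL''-(L')^2}{L^2}(x_2)=(\log|L|)''(x_2)\le-\frac{2\delta}\Lambda.
\]
Also $|L(x_1)|\le Q^\delta|L(x_2)|$. Together with \eqref{afe}, this gives
\begin{equation}\label{wron}
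|L(\hf+it,u)|^2\ll Q^{3\delta}\bigl|(LL''-(L')^2)(x_2)\bigr|.
\end{equation}

Now $2(LL''-(L')^2)(x)$ is the second derivative of $L(x+v)L(x-v)$ at $v=0$. Put
\[
\Delta=\xi\partial_\xi-\eta\partial_\eta,\qquad
\Omega(\xi,\eta)=(\xi\eta)^{1/2}\Delta^2\bigl(\bar w(\xi)\bar w(\eta)\bigr),
\]
and
\[
\phi_r(y)=\sqrt y\sum_{mn=r}\Omega(m\sqrt y,n\sqrt y).
\]
This vanishes unless $1\le ry\le16$. By \eqref{hecke}, with $N_d=e^{2x}/d^2$,
\begin{equation}\label{wron2}
2(LL''-(L')^2)(x)=\sum_{d\le4e^x}\frac{N_d^{1/2}}{d^{1+2it}}
\sum_{r\ge1}\frac{\lambda(r)}{r^{1/2+it}}\,\overline{\phi_r(1/N_d)}.
\end{equation}

We claim that the $\phi_r$ are the Fourier coefficients of a member of $\mathcal C$. Let
\[
\Theta(c,d)=\int\Omega(c,\eta)e(\eta d)\,d\eta,\qquad
\phi(g)=\sum_{v\in\mathbb Z^2}\Theta(vg).
\]
Then $\Theta$ is a Schwartz function, and Poisson summation in the second coordinate of $v$ gives \eqref{phi}. As $\Omega$ vanishes on both axes, $\Theta(0)=\int_{\mathbb R^2}\Theta=0$. So $\phi$ has mean zero, by Siegel's mean value formula.

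Since $\Delta$ commutes with multiplication by $(\xi\eta)^{1/2}$, the function $\Omega$ is the image under $\Delta$ of a smooth function of compact support. Hence $\Theta=(c\partial_c+d\partial_d+1)\Theta_1$ with a Schwartz function $\Theta_1$, and therefore
\begin{equation}\label{line}
\int_{-\infty}^\infty\Theta(zv)\,dz=0\qquad(v\in\mathbb R^2,\ v\ne0).
\end{equation}
Let $g=\n(x)\sa(y)\mathsf k$ with $y\ge\hf$ and $\mathsf k$ a rotation. The vectors $v=(c,d)$ with $c\ne0$ contribute $O(1)$ to $\phi(g)$, by rapid decay. Those with $c=0$ contribute $O(1)$, by Poisson summation and \eqref{line}. The operator $c\partial_c+d\partial_d$ commutes with the action of $\mathrm{SL}_2(\mathbb R)$, so the same argument applies to every derivative of $\phi$. This proves the claim, with bounds independent of $u$ and $t$.

At $x=x_2$ we have $N_d\le Q^{1+2\delta}$. Theorem 3 shows that \eqref{wron2} is $O(Q^{6/13+2\delta})$, and \eqref{wron} gives $L(\hf+it,u)\ll Q^{3/13+3\delta}$. As $Q\ll\kappa^2$ and $\delta$ is arbitrary, Theorem 1 is proved.

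\section{Discussion}

We end with some comments on the exponent; none of them is used in the proofs. After normalisation, the singular matrices contribute $P^{-1}$ to the amplified mean square. The other matrices contribute
\begin{equation}\label{balance}
P^{1/2}(P^4/Q)^{1/6},
\end{equation}
the first factor coming from Lemma 8 and the second from Lemma 7. The two contributions agree when $P=Q^{1/13}$.

In the language of \cite{BK2} and \cite{Ya}, the second contribution is a dual moment of $L(\hf,\pi)^3L(\hf+2it,\pi)$ over representations $\pi$ of level $q=p_1^2p_2^2$. In \cite{Ya} the last factor is estimated for each $\pi$ separately, by a hybrid bound of Burgess type. Lemma 7 takes the place of a mean square of Weyl strength over all $\pi$ of level $q$. Lemma 8 takes the place of the sixth moment that Cauchy's inequality then calls for.

Theorem 1 does not reach the exponent $1/6$ that \eqref{JM} provides away from the special points. Removing the factor $P^{1/2}$ from \eqref{balance} would only lower $3/13$ to $9/40$, so the Weyl bound at the special points appears to need a different idea. Our results are also less general than those of \cite{HY} and \cite{Ya}, which allow any level, central character and number field. The proof of Lemma 7 relies on the oscillating character being archimedean, and does not apply to a Dirichlet character of prime conductor.

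\end{document}
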